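\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sh}{\widehat\Sigma}
\newcommand{\cX}{\mathcal X}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{Calibrating parallel analysis: the Tracy--Widom law for\\ heterogeneous, dependent and heavy-tailed noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
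\maketitle

\begin{abstract}
Choosing the number of principal components at a stated error rate requires the distribution of the largest singular value of the noise. We prove that this distribution is asymptotically Tracy--Widom for noise with independent rows, a regular spectral edge, and quadratic forms that have $2+\delta$ moments. The entries within a row may otherwise be arbitrarily dependent, and each row may have its own covariance matrix. The moment assumption is sharp: the result is false for $\delta=0$. We obtain it from a Gaussian comparison theorem that applies jointly to several matrices built from the same rows. As a consequence, signflip parallel analysis is asymptotically exact for uncorrelated noise that is skewed, dependent and heavy-tailed, and it controls the probability of selecting too many components when a signal is present.
\end{abstract}

\section{Introduction}

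Principal component analysis (PCA) summarizes a data matrix by a few leading components, and its user must decide where the signal ends. In the model
\[
X=S+N\in\R^{n\times p},\qquad \operatorname{rank}S=k,
\]
this means comparing the singular values of $X$ with the norm of the unobserved noise $N$. Knowing the limit of $\|N\|$ is enough to find components that lie well above the noise. An error rate requires more, namely the fluctuations of $\|N\|$, which have relative size $n^{-2/3}$. In applications the noise level varies along both axes, the features are dependent, and the tails are heavy. This paper determines the fluctuations in the presence of all three.

\subsection{Related work}

Parallel analysis \cite{Horn,BE} compares the data with synthetic noise matrices; Dobriban \cite{Dob} analyzed its permutation version. Hong, Sheng and Dobriban \cite{HSD} proposed signflip parallel analysis (FlipPA) for heterogeneous noise. They proved type~I error control when there is no signal and the noise entries are independent and symmetric. They also proved consistency when a fixed positive margin is added to the cut-off. Their experiments use no margin and show little effect of skewness, and they raise the question of robustness to their assumptions.

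The Tracy--Widom law for PCA goes back to Johnstone \cite{Joh}. It extends to rows $\Sigma^{1/2}z$ where $z$ has independent entries \cite{EK,PY,LS,KY}. In that model Ding and Yang \cite{DY18} found the exact tail condition, which is slightly weaker than a finite fourth moment. They also treated independent entries with a variance profile \cite{DY22}.

Rows with dependent entries are usually studied through their quadratic forms. Variance bounds give the Mar\v{c}enko--Pastur law \cite{BZ,HSD}, and tail bounds for projections give the limit of the norm \cite{CT}. Bao and Xu \cite{BX} proved the Tracy--Widom law for unconditional log-concave rows. Fan, Ma, Paquette and Wang \cite{FMPW} and Ma and Misiakiewicz \cite{MM} proved local laws under concentration of quadratic forms. The closest work is that of Chen and Lyu \cite{CL}, who obtained the Tracy--Widom law under such concentration for rows with a common covariance matrix.

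\subsection{Heavy tails, dependence and the need for a new argument}

Concentration in this line of work is a very high probability bound, essentially equivalent to control of all moments \cite[Assumption 2]{FMPW}. With independent entries one reduces to that case by truncating the entries. With dependent entries a row can be large in any direction, so entrywise truncation does not help.

We show that $2+\delta$ moments of quadratic forms suffice and that two do not. We also allow covariance matrices that change from row to row and do not commute, and we identify the joint law of the noise and its signflipped copies. To our knowledge, each of these three features is new for rows with general dependence. The proof needs no local law for the non-Gaussian matrix.

\subsection{Organization}

Section~\ref{sec:method} recalls FlipPA. Section~\ref{sec:theory} states the results, and Section~\ref{sec:discuss} discusses their limits. The appendices contain the proofs.

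\section{Method: Signflip parallel analysis (FlipPA)}\label{sec:method}

Partition the features into groups. A \emph{signflip} of $X$ multiplies the entries in each row and group by a common uniform random sign, independently over rows and groups. Groups of size one give FlipPA, and larger groups give a version of the BlockFlipPA of \cite{HSD}. Fix integers $1\le T_*\le T$.
\begin{enumerate}
\item Draw $T$ independent signflips of $X$ and compute their operator norms.
\item Let $\hat k$ be the number of singular values of $X$ that exceed the $T_*$-th smallest of these norms.
\end{enumerate}
This is the upper-edge rule of \cite{HSD} with no margin. Its nominal level is $\alpha=1-T_*/(T+1)$.

\section{Theoretical Properties}\label{sec:theory}

Let $x_1^\top,\dots,x_n^\top$ be the rows of $N$, and put $\Sh=N^\top N/n$ and $\Sigma_j=\E x_jx_j^\top$. Eigenvalues $\lambda_i$ and singular values $\sigma_i$ are in decreasing order. We write $|\cdot|$ for the Euclidean norm, and $\|\cdot\|$, $\|\cdot\|_F$, $\|\cdot\|_*$ for the operator, Frobenius and nuclear norms. The constant $K\ge1$ is fixed as $n\to\infty$.

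\begin{condition}[Moments of quadratic forms]\label{c:mom}
The rows are independent, $p\le Kn$, and $\|\Sigma_j\|\le K$. There are a fixed $q>2$ and a sequence $K_n=n^{o(1)}$ such that, for all $j$ and all deterministic $A$,
\begin{equation}\label{eq:qf}
\|x_j^\top Ax_j-\tr\Sigma_jA\|_{L^q}\le K_n\|A\|_F .
\end{equation}
\end{condition}

With $q=2$ and $K_n$ bounded, \eqref{eq:qf} is the hypothesis used in \cite{HSD} for the Mar\v{c}enko--Pastur law. It holds for centered independent entries with bounded moments of order $2q$, for isotropic log-concave vectors \cite{BX}, and for bounded linear images of either.

We locate the edge by a variational description in the spirit of Lehner \cite{Leh}. Call $E>0$ \emph{feasible} if there are $a_1,\dots,a_n\in[0,1)$ such that
\begin{equation}\label{eq:dyson}
M=\Big(EI-\frac1n\sum_{j}\frac{\Sigma_j}{1-a_j}\Big)^{-1}\ \text{is positive definite},\qquad \frac1n\tr\Sigma_jM\le a_j\quad\text{for all }j.
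\end{equation}
With equality, these are the Dyson equations of \cite{BGC,AEK}. Call $E$ \emph{$K$-feasible} if the $a_j$ can be chosen so that $E$, $\|M\|$ and all $1/(1-a_j)$ are at most $K$. Let $E_+$ be the infimum of the feasible numbers.

\begin{condition}[Regular edge]\label{c:reg}
We have $p\ge n/K$ and $\Sigma_j\succeq I/K$ for all $j$, and $E_+$ is $K$-feasible.
\end{condition}

This condition says that no single row or direction creates an outlier. For a common covariance matrix, it is the usual subcriticality condition \cite{EK}. It holds for positive variance profiles that are constant on blocks of fixed proportions (Appendix~\ref{a:det}).

\subsection{Distribution of the noise upper-edge}

\begin{theorem}[Tracy--Widom law]\label{t:tw}
Under Conditions~\ref{c:mom} and~\ref{c:reg}, there are numbers $\gamma_n$, depending only on $\Sigma_1,\dots,\Sigma_n$ and bounded away from $0$ and $\infty$, such that
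\[
\gamma_n\,n^{2/3}\big(\lambda_1(\Sh)-E_+\big)\ \Rightarrow\ \mathrm{TW}_1 .
\]
\end{theorem}

The proof is in Appendix~\ref{a:tw}. The range of $q$ cannot be enlarged.

\begin{proposition}[Two moments do not suffice]\label{p:sharp}
Theorem~\ref{t:tw} fails for $q=2$, even for i.i.d.\ isotropic rows and bounded $K_n$.
\end{proposition}

\begin{proof}
Take $p=n$ and $x_j=\zeta_jg_j$ with $g_j$ standard Gaussian. Let $\zeta_j$ be independent of $g_j$, with $\zeta_j^2=5$ with probability $1/n$ and $\zeta_j^2=(n-5)/(n-1)$ otherwise. Then $\Sigma_j=I$ and $E_+=4$. Also $\operatorname{Var}(x_j^\top Ax_j)\le C(\tr A)^2/n+C\|A\|_F^2\le C\|A\|_F^2$. With probability tending to $1-1/e$, some row has $|x_j|^2/n=5+o(1)$, and then $\lambda_1(\Sh)\ge5-o(1)$.
\end{proof}

\subsection{Exactness of FlipPA}

\begin{theorem}[Calibration of FlipPA]\label{t:flip}
Suppose Conditions~\ref{c:mom} and~\ref{c:reg} hold and $\E N=0$. Suppose the groups have size at most $K$ and entries in different groups are uncorrelated. Let $S$ be independent of $N$, with rank at most $k$ and $\max_{i,j}|S_{ij}|=o_P(n^{-1/3})$.
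\begin{enumerate}
\item[(a)] We have $\limsup\Pr[\hat k>k]\le\alpha$. If $k=0$, then $\Pr[\hat k>0]\to\alpha$.
\item[(b)] If $\Pr[\sigma_k(X)\ge\|N\|+\sqrt n/K]\to1$, then $\Pr[\hat k<k]\to0$.
\item[(c)] Suppose in addition that $S=\sqrt n\sum_{i\le k}\theta_iu_iz_i^\top$, with $k$ fixed, $|\theta_i|\le K$, and random unit vectors satisfying $\|\E u_iu_i^\top\|,\|\E z_iz_i^\top\|\le K/n$. Then $\Pr[\hat k=k]\to1-\alpha$.
\end{enumerate}
\end{theorem}

The proof is in Appendix~\ref{a:flip}. Signflips need not preserve the law of the noise here. It is enough that they preserve its second moments. For uniformly random singular vectors and fixed $k$, the bound on $S$ allows signals up to $o(n^{1/6}/\log n)$ times the norm of the noise.

\subsection{Joint comparison with Gaussian noise}

Both theorems follow from the next one, which is our main result. It does not require the covariance matrices to be bounded below.

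\begin{theorem}[Gaussian comparison: general statement]\label{t:main}
Suppose Condition~\ref{c:mom} holds. Partition the features into a fixed number of blocks, and let $\Sh_\ell$ be the corresponding principal submatrices of $\Sh$. Suppose $E_\ell$ is $K$-feasible for the $\ell$-th principal submatrices of $\Sigma_1,\dots,\Sigma_n$. For a fixed finite list of pairs $(\ell_a,k_a)$, put $V_a=n^{2/3}(\lambda_{k_a}(\Sh_{\ell_a})-E_{\ell_a})$. Let $\widetilde\Pr$ refer to independent rows $\mathcal N(0,\Sigma_j)$. There is $c=c(q)>0$ such that, for large $n$ and all $|t_a|\le n^c$,
\[
\widetilde\Pr[V_a\le t_a-n^{-c}\ \forall a]-n^{-c}\le\Pr[V_a\le t_a\ \forall a]\le\widetilde\Pr[V_a\le t_a+n^{-c}\ \forall a]+n^{-c}.
\]
\end{theorem}

The proof, in Appendix~\ref{a:main}, replaces one row at a time, as in \cite{PY}. Each replacement is expanded in powers of $\psi=n^{-1/3}$, so the error must be $o(\psi^3)$. There are two obstacles.

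First, the expansion needs more than three moments, and we have only $q$. However, a row is nearly orthogonal to the leading eigenvectors of the other rows, and this upgrades $q$ moments to almost $3q/2$. We build this property into a smooth cutoff that multiplies the test function. The cutoff equals one with high probability for Gaussian rows, and the comparison itself then transfers this to general rows. The circular structure is related to the self-consistent comparison of \cite{KY}.

Second, the terms of order $\psi^2$ and $\psi^3$ involve fourth and sixth moments, which do not match the Gaussian ones. A decorrelation identity shows that the leading eigenvectors barely see the difference.

\section{Discussion}\label{sec:discuss}

With independent rows and a regular edge, the fluctuations of the noise norm depend only on second moments as soon as quadratic forms have more than two moments. Three restrictions remain. We do not treat dependence across rows or irregular edges. Our results are asymptotic and the exponent $c$ is small, so they complement the finite-sample guarantee of \cite{HSD}. Finally, Theorem~\ref{t:flip} does not cover signals strong enough to move the edge of the signflipped data, where shadowing begins.

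\appendix

\section{Useful lemmas}

We write $U\prec V$ if $\Pr[|U|>n^\ep V]\le n^{-D}$ for all fixed $\ep,D>0$ and large $n$. ``With high probability'' means with probability at least $1-n^{-D}$ for every fixed $D$.

\subsection{The Dyson equation}\label{a:det}

Let $E_*$ be $K$-feasible with witness $a^*$, and let $E=E_*+\kappa$ with $\kappa\ge0$. The map $a\mapsto(\tr\Sigma_jM/n)_j$ increases in $a$ and decreases in $E$. Iterating it from $0$ gives its least fixed point $a(E)\le a^*$. Let $M=M(E)$ be the corresponding matrix, and set
\[
b_j=\frac1{1-a_j}\in[1,K],\qquad L_{ij}=\frac{b_j^2}{n^2}\tr\Sigma_iM\Sigma_jM,\qquad \Gamma=1+\kappa^{-1/2}.
\]

\begin{lemma}[Stability]\label{l:stab}
For $\kappa>0$, the spectral radius of $L$ is below one and $\|(I-L)^{-1}\|_{\infty\to\infty}\le C\Gamma$. Moreover, $0\le\tr(M(E)-M(E+h))/n\le C\Gamma h$ for $h\ge0$.
\end{lemma}

\begin{proof}
Put $d=a^*-a\ge0$ and $c_i=\tr\Sigma_iM^2/n$. We have $(A-D)^{-1}-A^{-1}\succeq A^{-1}DA^{-1}$ when $A$ and $A-D$ are positive definite, and $b_j^*-b_j\ge b_j^2(d_j+d_j^2)$. Hence $d\ge\kappa c+L(d+d^2)$ entrywise.

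Let $\varrho$ be the spectral radius of $L$, which we may assume positive, and let the probability vector $v$ be a left Perron eigenvector. Since $L\mathbf 1\le Cc$, we have $v\cdot c\ge\varrho/C$. Thus $v\cdot d>0$ and
\[
(1-\varrho)\,v\cdot d\ge\varrho\kappa/C+\varrho\,(v\cdot d)^2\ge2\varrho\sqrt{\kappa/C}\;v\cdot d .
\]
So $\varrho<1$ and $1/(1-\varrho)\le C\Gamma$. Conjugating $L$ by $\operatorname{diag}(b)$ makes it symmetric, so $\|(I-L)^{-1}\|\le C\Gamma$. The $\ell_\infty$ bound follows from $(I-L)^{-1}=I+L(I-L)^{-1}$ and $0\le L_{ij}\le C/n$.

Now let $d=a(E)-a(E+h)\ge0$. The same matrix inequality gives
\[
M(E)-M(E+h)\preceq M\Big(hI+\frac1n\sum_jb_j^2d_j\Sigma_j\Big)M .
\]
Therefore $d\le hc+Ld$, so $d\le C\Gamma h$, and the trace bound follows.
\end{proof}

For a block variance profile with entries in $[1/K,K]$, the least solution is constant on the blocks. For $E>E_+$, the bound $\varrho\le1$ gives $(\sum_jb_j^2/n)(\tr M^2/n)\le K^2$. Since $b_j\ge1$ and $M\succeq I/E$, both $b$ and $M$ stay bounded as $E\downarrow E_+$. This verifies Condition~\ref{c:reg} for such profiles.

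\subsection{Estimates for Gaussian rows}

Here the rows are independent $\mathcal N(0,\Sigma_j)$. Put $R=(EI-\Sh)^{-1}$, $m(B)=\tr B(R-M)/n$ and $\beta_j=1+x_j^\top Rx_j/n$. A superscript $(j)$ means that row $j$ is removed, with $M$ unchanged. We use
\begin{equation}\label{eq:id}
R-M=M\Big(\Sh-\frac1n\sum_jb_j\Sigma_j\Big)R,\qquad Rx_j=\beta_jR^{(j)}x_j,\qquad \frac1{\beta_j}=1-\frac{x_j^\top R^{(j)}x_j}n .
\end{equation}
The next two proofs use recursive moment estimates of the kind developed in \cite{HKR}.

\begin{lemma}[Averaged law outside the spectrum]\label{l:avg}
Fix $\delta>0$. Suppose $\upsilon\le n^{-1/4}$ and $1+\kappa_1^{-1/2}\le n^{-\delta}\min(1/\upsilon,n\upsilon^2)$. With high probability, $\lambda_1(\Sh)<E_*+\kappa_1$. Uniformly in $\kappa_1\le\kappa\le n$, we have $\|R\|_F\le n\upsilon$ with high probability, $\beta_j-b_j\prec\upsilon$, and $m(B)\prec(\Gamma\upsilon^3)^{1/2}$ for $B\in\{I,\Sigma_1,\dots,\Sigma_n\}$.
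\end{lemma}

\begin{proof}
Fix $E\in[E_*+\kappa_1,2n^2]$. Let $\fn$ be the maximum of $\|R\|_F/n$ and the $|m(B)|$ for the listed $B$, with $\fn=\infty$ if $\lambda_1(\Sh)\ge E$. Put $\zeta_j(B)=(x_j^\top R^{(j)}Bx_j-\tr\Sigma_jR^{(j)}B)/n$.

\emph{Step 1: removing a row.} Suppose $\min(\fn,\fn^{(j)})\le2\upsilon$. Then $\fn^{(j)}\le C\upsilon$, because if $\fn\le2\upsilon$ the matrix $R-R^{(j)}$ has rank at most one and lies between $0$ and $R$. Gaussian concentration of quadratic forms gives $\zeta_j(B)\prec\upsilon$ for deterministic bounded $B$. Hence, with high probability, $E>\lambda_1(\Sh)$ and
\[
\beta_j-b_j\prec\upsilon,\qquad \|R-R^{(j)}\|_*\prec n\upsilon^2,\qquad \fn-\fn^{(j)}\prec\upsilon^2 .
\]

\emph{Step 2: linearization.} On $\{\fn\le2\upsilon\}$ we have $\beta_j=b_j+b_j^2(m(\Sigma_j)+\zeta_j(I))+O_\prec(\upsilon^2)$. So \eqref{eq:id} gives, for deterministic bounded $B$,
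\[
m(B)=\frac1n\sum_j\Big[b_j\zeta_j(BM)+b_j^2\big(m(\Sigma_j)+\zeta_j(I)\big)\frac{\tr\Sigma_jRBM}n\Big]+O_\prec(\upsilon^2).
\]
In particular $m(B)\prec\upsilon$ for all such $B$, so we may replace $R$ by $M$ in the trace. Solving the resulting linear system by Lemma~\ref{l:stab}, we find for each listed $B$ deterministic bounded matrices $B_j$ with
\[
m(B)=\frac\Gamma n\sum_j\zeta_j(B_j)+O_\prec(\Gamma\upsilon^2).
\]

\emph{Step 3: moments.} Let $\chi$ be a Lipschitz function of $\fn/\upsilon$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty]$, and put $U=\chi\,m(B)$. Then $|U|\le2\upsilon$, $\chi-\chi^{(j)}\prec\upsilon$ and $U-U^{(j)}\prec\upsilon^2$. For every integer $l\ge1$, $\E[\zeta_j(B_j)\chi^{(j)}(U^{(j)})^{2l-1}]=0$. Subtracting this gives
\[
\E U^{2l}=\E[\chi\,m(B)U^{2l-1}]\prec\Gamma\upsilon^3\,\E(|U|+\upsilon^2)^{2l-2}.
\]
Thus $U\prec(\Gamma\upsilon^3)^{1/2}\le n^{-\delta/2}\upsilon$.

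\emph{Step 4: continuity.} With high probability, $\fn\le\upsilon$ for all $E\ge n^2$, and Step 3 holds on a grid of mesh $n^{-10}$ and on its shift by $h=1/(n\upsilon)$. Suppose $\fn\le\upsilon$ on $[E,\infty)$ for a grid point $E$. By Lemma~\ref{l:stab},
\[
\sum_i\frac{h^2}{(E-\lambda_i)(E+h-\lambda_i)}=h\tr\big(R(E)-R(E+h)\big)\le C\Gamma nh^2+2n^{-\delta/3}=o(1).
\]
So $E-\lambda_1\ge h$ and $h^2\tr R^2=o(1)$. Hence $\fn\le\upsilon/2$ at $E$, and $\fn\le\upsilon$ down to the next grid point. Induction completes the proof.
\end{proof}

\begin{lemma}[Delocalization]\label{l:iso}
Fix $\delta>0$ and let $n^{-2/3+\delta}\le\kappa\le2$. Then $|Rv|^2\prec\kappa^{-1/2}$ for deterministic unit vectors $v$, and $|Rx_j|^2\prec n\kappa^{-1/2}$.
\end{lemma}

\begin{proof}
Use Lemma~\ref{l:avg} with $\upsilon=n^{-1/3}\le\sqrt\kappa$. With high probability $E-\lambda_1\ge\kappa/2$, and so $\kappa\tr R^2\le C\tr(R(E)-R(E+\kappa))\le Cn\sqrt\kappa$. The second claim now follows from \eqref{eq:id}.

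Let $\cG=((E+i\kappa)I-\Sh)^{-1}$ and $\beta_j^\circ=1+x_j^\top\cG x_j/n$. Then $|\beta_j^\circ-\beta_j|\le\kappa|Rx_j|^2/n$, so $\beta_j^\circ-b_j\prec\sqrt\kappa$. Removing row $j$ changes $|\cG v|$ by a factor $1+O_\prec(n^{-1/3})$. Hence $|x_j^\top\cG v|^2\prec|\cG v|^2=|\operatorname{Im}v^\top\cG v|/\kappa$.

For real unit vectors $v,v'$, let $y=v^\top(\cG-M)v'$ and $w_j=\Sigma_jMv$. Apply the first identity of \eqref{eq:id} at $E+i\kappa$ and integrate by parts in the factor $v^\top Mx_j$. With $J=\bar y|y|^{2l-2}$, this gives
\begin{align*}
\E|y|^{2l}=\frac1n\sum_j\E\Big[&(\beta_j^\circ-b_j)(w_j^\top\cG v')J+\frac{(x_j^\top\cG w_j)(x_j^\top\cG v')}nJ\\
&+(x_j^\top\cG v')\,\partial_jJ\Big]-i\kappa\,\E[v^\top M\cG v'J].
\end{align*}
Here $\partial_j$ is the derivative in $x_j$ along $w_j$, so $\partial_j\cG=\cG(w_jx_j^\top+x_jw_j^\top)\cG/n$. Put $\Phi=\sqrt\kappa+\sup_{v,v'}\|y\|_{L^{2l}}$. H\"older's inequality gives $\Phi\prec(\sqrt\kappa+1/(n\kappa))(1+\Phi)$, and $1/(n\kappa)\le\sqrt\kappa$.

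Fix a small $\ep>0$. If $\kappa\le n^{-\ep}$, we absorb the term in $\Phi$ on the right. Otherwise we use $\Phi\le C/\kappa$. It follows that $\Phi\prec\sqrt\kappa$. Finally, with high probability $|Rv|^2\le5|\cG v|^2\le5|v^\top(\cG-M)v|/\kappa$.
\end{proof}

\section{Proof of Theorem~\ref{t:main}}\label{a:main}

\subsection{Parameters and truncation}

Put $\psi=n^{-1/3}$. Fix $r$ with $3<r<\min(3q/2,7/2)$. Since $2r/3<q$, we can fix $\delta>0$ with
\begin{equation}\label{eq:delta}
n^{-q+(10q+200)\delta}\le\psi^{2r}.
\end{equation}
Let $\Lambda=n^\ep$, where $\ep>0$ is chosen last and is small in terms of $q$. In this appendix, $u\lesssim v$ means $u\le C_\ep\Lambda^Cv$, with an exponent $C$ that depends only on $q$. This notation absorbs $K_n$ and powers of $\log n$.

We first reduce to rows with $|x_j|^2\le4K^2n$. Put $\varsigma^2=2K^2n\ge2\tr\Sigma_j$. Move the mass at each $x$ with $|x|>\varsigma$ to $\varsigma x/|x|$, and multiply it by $|x|^2/\varsigma^2$. This preserves the second moment matrix. By \eqref{eq:qf} with $A=I$, the moved mass is $n^{-q/2+o(1)}$, both before and after the move. The total mass is now $1+\pi_j$. Normalize it, and multiply the vector by $\sqrt{1+\pi_j}$. The resulting law $\mu_j$ has second moment $\Sigma_j$.

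The law $\mu_j$ satisfies \eqref{eq:qf} with a constant $n^{o(1)}$. Indeed, with $\theta=\varsigma^2/|x|^2\le1$, the moved mass contributes at most
\[
C\,\E\big[\theta^{q-1}|x^\top Ax-\tr\Sigma_jA|^q+\theta^{-1}|\tr\Sigma_jA|^q;\ |x|>\varsigma\big]\le n^{o(1)}\|A\|_F^q .
\]
As $q>2$, the old and new rows can be coupled so that, with probability $1-n^{-c}$, all eigenvalues agree up to a factor $1+O(1/n)$.

Let $\tilde\mu_j$ be the same truncation of $\mathcal N(0,\Sigma_j)$. In this case all errors are smaller than any power of $n$, so Lemmas~\ref{l:avg} and~\ref{l:iso} still apply. Let $\cM$ consist of all $\mu_j$, all $\tilde\mu_j$, and the uniform law on $\{\pm1\}^p$. For $x\sim\nu\in\cM$ with second moment $\Sigma$, a matrix $P$, and a Hilbert-valued function $f$, \eqref{eq:qf} and duality give
\begin{equation}\label{eq:bessel}
\||P^\top x|\|_{L^{2q}}\lesssim\|P\|_F,\qquad \|\E\,x\otimes f(x)\|_F+\|\E\,(xx^\top-\Sigma)\otimes f(x)\|_F\lesssim\|f\|_{L^2}.
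\end{equation}

\subsection{The cutoff}

A \emph{state} $\cX$ is a family of rows $(x_j)_{j\in I}$, where $I\subset\{1,\dots,n\}$. Its covariance matrix is $n^{-1}\sum_{j\in I}x_jx_j^\top$. A \emph{channel} is a pair $s=(\ell,i)$ with $i\ge0$ and $\kappa_s=2^i\Lambda\psi^2\le2$. Put
\[
w_s=\sqrt{\kappa_s}/\psi,\qquad G_s=\psi^2\big((E_\ell+\kappa_s)I-\Sh_\ell\big)^{-1},\qquad A_s=w_s^{1/4}G_s .
\]
Let $M_s,a_{js},b_{js}$ be the quantities of Appendix~\ref{a:det} for block $\ell$ at $E_\ell+\kappa_s$. We pad $G_s$ and $M_s$ with zeros to size $p\times p$.

The state is \emph{admissible} if $G=\sum_\ell G_{(\ell,0)}$ exists and is positive definite. The $G_s$ then commute and satisfy $0\preceq G_s\preceq G$. Define
\[
Q=G^{1/8},\qquad Y(y)=\sum_sw_s|G_sy|^2,\qquad t(y)=1+\frac{Y(y)}\Lambda,\qquad \hat y=\frac y{\sqrt{\Lambda+Y(y)}} .
\]
For each eigenvalue, consider the channel whose $\kappa_s$ is closest to its distance from $E_\ell+\Lambda\psi^2$. This gives the first inequality below. The other two follow from it by the Cauchy--Schwarz and H\"older inequalities. For $|x|,|y|\le C\sqrt n$,
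\begin{equation}\label{eq:Y}
y^\top G^{3/2}y\le CY(y),\qquad |Q^{-1}A_sy|^2\le CY(y),\qquad \psi|x^\top G_sy|\le C\big(Y(x)Y(y)\big)^{1/3}.
\end{equation}

Let $g(t)=t^{l}(1+t/\Lambda)^{20-l}$ with $l=r/(3\ep)>20$. For $t\ge1$ it satisfies
\begin{equation}\label{eq:g}
t\le C_\ep g(t),\qquad g(t)\le\psi^{-r}t^{20},\qquad t^{20}\mathbf 1_{t>\Lambda}\lesssim\psi^rg(t).
\end{equation}
Put $\tau_{js}=\tr\Sigma_jG_s-a_{js}/\psi$, and define
\[
u_\nu=\int g(t(y))\,d\nu(y)\ \ (\nu\in\cM),\qquad u_j=1+\frac{t(x_j)}\Lambda\ \ (j\in I),\qquad u_{js}=1+\tau_{js}^2\ \ (j\le n).
\]
Let $\fN=\sum(u/\Lambda)^{\lceil2/\ep\rceil}$, where the sum is over all these quantities. Set $\fN=\infty$ for states that are not admissible. Lemmas~\ref{l:avg} and~\ref{l:iso} give $|\tau_{js}|\le1$, $Y(x_j)\prec1$ and $Y(y)\prec1$ for each fixed $|y|\le C\sqrt n$. With Markov's inequality for $u_\nu$, this shows that
\begin{equation}\label{eq:gauss}
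\fN\le1\quad\text{with high probability when }x_j\sim\tilde\mu_j\text{ for all }j .
\end{equation}

Call a state \emph{tame} if it is admissible and all $u_\nu$ and $u_{js}$ are at most $\Lambda^2$. States with $\fN\le10$ are tame. Integrating \eqref{eq:Y} over $\{\pm1\}^p$ shows that, on tame states,
\begin{equation}\label{eq:tame}
\tr G^{3/2}+\sqrt{w_s}\,\|G_s\|_F+\|Q^{-1}A_s\|_F+\psi\tr G\lesssim1 .
\end{equation}
On admissible states $\|\Sh_\ell\|\le C$. So for every matrix $P$, even one that depends on all the rows,
\begin{equation}\label{eq:path}
\frac1n\sum_{j\in I}|PM_sx_j|^2\le C\|P\|_F^2 .
\end{equation}

\subsection{Adding one row}

Let $\cX'$ be obtained from $\cX$ by adding a row $x$ with index $j$. Primes refer to $\cX'$. Put $Z_s=x^\top G_sx-a_{js}/\psi$. If $\cX'$ is admissible, then so is $\cX$, and
\begin{equation}\label{eq:update}
G_s'=G_s+\psi\beta_sG_sxx^\top G_s,\qquad G_s'x=\beta_sG_sx,\qquad \beta_s=\frac{b_{js}}{1-b_{js}\psi Z_s}=1+\psi x^\top G_s'x .
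\end{equation}
Let $\rho(x,y)=\psi\max_s|x^\top G_s\hat y|$. Since $Y(\hat y)\le1$, \eqref{eq:bessel} gives $\|\rho(x,y)\|_{L^4(x)}\lesssim\psi$. Call $y$ a \emph{jump} if $\rho(x,y)>n^{-\delta}$.

\begin{lemma}[Jumps are rare]\label{l:jump}
Let $\cX$ be admissible.
\begin{enumerate}
\item[(i)] For fixed $|y|\le C\sqrt n$ and $x\sim\nu\in\cM$, we have $\Pr[Y(x)\le\Lambda^2,\ y\text{ is a jump}]\lesssim\psi^r/n$.
\item[(ii)] Fix $x$ with $\cX'$ admissible and $Y(x),\beta_s\lesssim1$. If $y$ is not a jump, then $|t'(y)/t(y)-1|\lesssim\rho(x,y)$. For every $\nu\in\cM$, we have $\int_{\rm jumps}[g(t(y))+g(t'(y))]\,d\nu(y)\lesssim\psi^r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Split $G_s$ according to whether the eigenvalue of $G$ exceeds $\psi^2n^{4\delta}$. By \eqref{eq:Y}, the upper part contributes at most $Cn^{-2\delta}Y(x)^{1/2}$ to $\rho(x,y)$, which is $o(n^{-\delta})$. The lower part of $\psi G_s$ has norm at most $n^{4\delta-1}$. By \eqref{eq:bessel}, its contribution has $L^{2q}$ norm $\lesssim n^{4\delta-1/2}$ in either variable when the other is fixed. So a jump has probability $\lesssim n^{-q+10q\delta}$ in either variable. With \eqref{eq:delta}, this proves (i).

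The lower part also contributes at most $Cn^{4\delta}Y(y)^{-1/2}$, so every jump has $Y(y)\lesssim n^{10\delta}$. By \eqref{eq:update},
\[
\big|Y'(y)^{1/2}-Y(y)^{1/2}\big|\lesssim\rho(x,y)(\Lambda+Y(y))^{1/2}.
\]
This proves the first claim of (ii), and it shows that jumps have $Y'(y)\lesssim n^{10\delta}$. The second claim follows from \eqref{eq:g} and \eqref{eq:delta}.
\end{proof}

For tame $\cX$, call $x$ \emph{light} if $Y(x)\le\Lambda^2$, all $\psi|Z_s|\le1/(2K)$, and no row of $\cX$ is a jump. For $\theta\in(0,1)$, let $\Pi=\Pi_\theta$ be the spectral projection of $G$ onto $[\theta,\infty)$.

\begin{lemma}[A new row is light]\label{l:light}
\leavevmode
\begin{enumerate}
\item[(i)] If $\fN'\le10$, then $\cX$ is tame.
\item[(ii)] Let $\cX$ be tame and let $x\sim\mu_j$ or $\tilde\mu_j$. Then $\|Y(x)\|_{L^{20}}\lesssim1$ and $\Pr[x\text{ is not light}]\lesssim\psi^r$. Moreover, $\|x^\top Bx-\tr\Sigma_jB\|_{L^r}\lesssim1$ for $B=G_s$ and $B=\Pi G_s$.
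\item[(iii)] If $x$ is light, then $\cX'$ is admissible, $\beta_s\le2K$, and $\fN'=(1+o(1))\fN+O(n^{-2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), the term $u_j'$ of $\fN'$ gives $Y(x)\le Y'(x)\lesssim1$. Then $\beta_s\lesssim1$ by \eqref{eq:update} and \eqref{eq:Y}. Lemma~\ref{l:jump}(ii) gives $u_\nu\le(1+o(1))u_\nu'+o(1)$, and each $\tau$ changes by $\lesssim\psi$. This proves (i). The same estimates prove (iii), since the one new term of $\fN'$ is $O(n^{-2})$.

For (ii), \eqref{eq:g} gives $\E[Y(x)^{20};Y(x)>\Lambda^2]\lesssim\psi^r$. Let $Z=x^\top Bx-\tr\Sigma_jB$. By \eqref{eq:Y} and \eqref{eq:tame}, $|Z|\lesssim Y(x)/\psi$ on $\{Y(x)>\Lambda^2\}$. So this event contributes $\lesssim1$ to $\E|Z|^r$.

On the complement, split $B$ at level $\vartheta$ of $G$. The upper part contributes $\lesssim\vartheta^{-1/2}$ to $|Z|$, and the lower part has Frobenius norm $\lesssim\vartheta^{1/4}$. Choose $\vartheta$ so that the first bound equals $z/2$. Then \eqref{eq:qf} gives
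\[
\Pr[|Z|>z,\ Y(x)\le\Lambda^2]\lesssim(z^{-1/2}/z)^q=z^{-3q/2}.
\]
As $r<3q/2$, we get $\|Z\|_{L^r}\lesssim1$, and hence $\|Z_s\|_{L^r}\lesssim1$. The probability bound follows from Markov's inequality and Lemma~\ref{l:jump}(i).
\end{proof}

\subsection{The test function}\label{a:test}

Take $|t_a|\le\Lambda/2$. Put $z_a=1/(\Lambda-t_a)+i\eta$, where $\eta=\Lambda^{-C_0}$ and $C_0$ is a large absolute constant. With $s=(\ell_a,0)$, define
\[
\xi_a=\frac1\pi\operatorname{Im}\tr\big[\log(I-G_s/z_a)+G_s/z_a\big],\qquad H_a=G_s(z_aI-G_s)^{-1}.
\]
Let $F=\chi(\fN)f(\xi)$. Here $f$ is a fixed smooth function with bounded derivatives, and $\chi$ is smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty]$. Both take values in $[0,1]$.

We regard $F$ as a function of an array $e$. Its coordinates, which we call \emph{probes}, are $\log t(y)$ with one copy of the variable $y$ for each $\nu\in\cM$, the $\log t(x_j)$, the $\tau_{js}$ and the $\xi_a$. Each $u$ is an integral or a value of a function of one coordinate. This function is bounded below, and its derivatives are bounded by $C_\ep$ times itself.

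By the chain rule, the $d$-th derivative of $F$ is integration against a signed measure $W_d$ on $d$-tuples of probes. In the formula for $W_d$, replace each derivative of $\chi$ and $f$ by a constant, and each derivative of the functions above by its bound. This gives a positive measure $\fm_d\ge|W_d|$. For $d\le4$ and $\fN\le10$ it has mass at most $C_\ep$. It changes by a bounded factor when $e$ moves by at most one in supremum norm.

Let $x$ be light and $\fN\le7$. Let $h=e'-e$ on the old probes that are not jumps, and $h=0$ on jumps. By Lemmas~\ref{l:jump} and~\ref{l:light}:
\begin{enumerate}
\item[(T1)] We have $\|h\|_\infty=o(1)$, and each coordinate of $h\mathbf 1_{\rm light}$ has $L^4(x)$ norm $\lesssim\psi$.
\item[(T2)] Ignoring the new probe and replacing $e'$ by $e+h$ changes $F$, and changes $W_d$ in total variation, by $\lesssim\psi^r$. Tuples containing a jump have $\fm_d$-mass $\lesssim\psi^r$.
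\item[(T3)] We have $|W_d(e+h)-W_d(e)|\le C_\ep\int|h(\omega)|\,\fm_{d+1}(\cdot,d\omega)$, by the mean value theorem.
\end{enumerate}
The same statements hold for any other fixed smooth cutoff of $\fN$ supported in $[0,6]$.

The increments are explicit. From \eqref{eq:update} and the determinant lemma,
\begin{equation}\label{eq:incr}
\begin{aligned}
t'(y)/t(y)-1&=\sum_s\big[2\psi\beta_s\,x^\top(w_sG_s^2\hat y\hat y^\top G_s)x+\psi^2\beta_s^2\,(x^\top A_s^2x)(x^\top A_s\hat y)^2\big],\\
\tau_{js}'-\tau_{js}&=\psi\beta_s\,x^\top G_s\Sigma_jG_sx,\\
\xi_a'-\xi_a&=\pi^{-1}\operatorname{Im}\big[\log(1-\psi\beta_s\,x^\top G_sH_ax)+\psi\beta_s\,x^\top G_s^2x/z_a\big].
\end{aligned}
\end{equation}
Each matrix of a quadratic form in \eqref{eq:incr} can be written as $P_1P_2^\top$. The factors are among $A_sU$ with $U$ deterministic and bounded, $H_a$ or its conjugate, $A_s\hat y$, and $\sqrt{w_s}A_sG_s\hat y$. By \eqref{eq:Y} and \eqref{eq:tame}, each factor has $\|Q^{-1}P\|_F\lesssim1$. Apart from $(A_s\hat y)(A_s\hat y)^\top$, each of these matrices also has the form $A_sP$, with $P=UP_2^\top$ or $P=(\sqrt{w_s}G_s\hat y)(A_s\hat y)^\top$. We call such a matrix $A_sP$ \emph{leading}.

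We record how these matrices change when a light row $x$ is added and $y$ is not a jump. The resolvents follow \eqref{eq:update}. Also $H_a'-H_a$ is $\psi H_axx^\top H_a$ times a scalar $\lesssim1$, and $\hat y'=(1+\psi f_0)\hat y$ with $\psi|f_0|\lesssim\rho(x,y)$. The product rule therefore gives the following. Let $A_sP$ be leading, and let $B$ be $G_{s'}$ or any matrix in \eqref{eq:incr}.
\begin{enumerate}
\item[(T4)] We have $\|PQ^{-1}\|_F\lesssim1$ and $\|Q^{-1}BQ^{-1}\|_F\lesssim1$. If $B\ne G_{s'}$, also $\|Q^{-1}BQ^{-1}\|_*\lesssim1$.
\item[(T5)] We have $\|(P'-P)Q^{-1}\|_F\le\psi f_1$. Up to transposition of terms, $B'-B$ is a sum of boundedly many terms of the forms $\psi f_2B$ and $\psi(QDx)(Qf_3)^\top$. Here $D$ does not depend on $x$ and $\|D\|_F\lesssim1$. Each $|f_i|$ is $\lesssim1/\psi$ and has $L^4(x)$ norm $\lesssim1$ on the event considered.
\end{enumerate}

\subsection{A decorrelation lemma}

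A \emph{random state} has independent rows, with row $j$ drawn from $\mu_j$ or $\tilde\mu_j$, and omits at most three indices. For such a state $\cX'$ and $j\in I$, let $\cX$ be the state without row $j$. Write $\E_\star$ for expectation combined with the average $n^{-1}\sum_{j\in I}$, and put $x=x_j$. Let $\mathcal L$ be the event that $\cX$ is tame and $x$ is light.

\begin{lemma}[Decorrelation]\label{l:dec}
Let $\Xi$ be a matrix function of the state that vanishes unless $\fN\le6$, with $\|\Xi\|_*\lesssim1$. Then
\[
|\E\tr A_s'\Xi'|\lesssim\psi^{3/2}+\psi\,\E_\star\big(\|\Xi\|_F+\|\Xi'\|_F\big)+\E_\star\mathbf 1_{\mathcal L}\big(\|\Xi'-\Xi\|_F+|(\Xi'-\Xi)M_sx|\big).
\]
\end{lemma}

\begin{proof}
We drop the index $s$. By the first identity of \eqref{eq:id},
\[
\E\tr A'\Xi'=w^{1/4}\psi^2\,\E\tr M\Xi'+\E_\star\big[x^\top A'\Xi'Mx-b_j\tr\Sigma_jA'\Xi'M\big]+O_\lesssim(1/n),
\]
where the error comes from the omitted rows. The first term is $\lesssim\psi^{7/4}$.

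If $\Xi'\ne0$, then $|A'x|\lesssim1$ because of the term $u_j'$ in $\fN'$, and so the bracket is $\lesssim\sqrt n$. By Lemma~\ref{l:light}, the event $\{\Xi'\ne0\}\setminus\mathcal L$ has probability $\lesssim\psi^r$. It contributes $\lesssim\psi^r\sqrt n\le\psi^{3/2}$.

On $\mathcal L$ we have $A'x=\beta Ax$, so the bracket equals
\begin{align*}
&\beta\,x^\top A(\Xi'-\Xi)Mx+(\beta-b_j)\,x^\top A\Xi Mx-b_j\tr\Sigma_j(A'\Xi'-A\Xi)M\\
&\qquad+b_j\big[x^\top A\Xi Mx-\tr\Sigma_jA\Xi M\big].
\end{align*}
The first three terms obey the stated bound. Indeed, $|Ax|\lesssim1$, $|\beta-b_j|\lesssim\psi|Z|$, $\||\Xi Mx|\|_{L^2(x)}\lesssim\|\Xi\|_F$ and $\|A'-A\|_F\lesssim\psi$. Given $\cX$, the last term has mean zero and $L^2$ norm $\lesssim1$. Restricting it to $\mathcal L$ therefore costs $\lesssim\psi^{r/2}\le\psi^{3/2}$.
\end{proof}

\subsection{Fourth and sixth moments in the leading directions}

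Fix an index $i$, and put $\cD=\mu_i-\tilde\mu_i$ and $\cK=\int y^{\otimes4}d\cD$. The signed measure $\cD$ annihilates constants and quadratic forms, and $\cK$ is fully symmetric. We write $\cK(B)$ for the matrix obtained by contracting $\cK$ with $B$, and $\cK(v,v')=\cK(vv'^\top)$. Now $\langle\cK(B),B'\rangle$ is a difference of two covariances of quadratic forms, so $\|\cK(B)\|_F\lesssim\|B\|_F$. For a symmetric matrix $O$, put
\[
\Theta(O)=\sup_{\|B\|_F\le1}\|O\,\cK(OBO)\|_F .
\]

\begin{lemma}[Contraction with a random row]\label{l:key}
Let $x\sim\nu\in\cM$, and let $M,D_1,D_2$ be deterministic with $\|M\|\le K$. Then
\[
\big\|\,\|D_2^\top O\,\cK(Mx,OD_1x)\,O\|_F\big\|_{L^2}\lesssim\Theta(O)\|D_1\|_F\|D_2\|_F .
\]
\end{lemma}

\begin{proof}
The entries of this matrix are quadratic forms in $x$. Its mean is $D_2^\top O\cK(OD_1\Sigma M^\top)O$. By duality, $\|O\cK(OB)O\|_F\le\Theta(O)\|B\|_F$, so the mean obeys the bound. By \eqref{eq:qf} and the symmetry of $\cK$, the sum of the variances is
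\begin{align*}
&\lesssim\sum_{a,b}\|\cK(OD_2e_a,Oe_b)\,OD_1\|_F^2\\
&=\sum_{a,c}\|O\,\cK(OD_2e_a,OD_1e_c)\|_F^2\le\Theta(O)^2\|D_1\|_F^2\|D_2\|_F^2 ,
\end{align*}
where $e_a$ denotes the standard basis.
\end{proof}

\begin{lemma}[The mismatch is small]\label{l:small}
Let $\cT_4=\int y\otimes(Gy)^{\otimes3}d\cD$ and $\cT_6=\int(Gy)^{\otimes6}d\cD$. There is an absolute constant $c_1>0$ with the following property. For random states that omit at most two rows,
\[
\E\mathbf 1_{\fN\le5}\|\cT_4\|_F^2\lesssim n^{-1/6},\qquad \E\mathbf 1_{\fN\le5}\Theta(Q)\lesssim n^{-c_1}.
\]
For random states that omit one row, $\E\mathbf 1_{\fN\le3}\|\cT_6\|_F^2\lesssim n^{-1/12}$.
\end{lemma}

\begin{proof}
Let $\cT$ be either tensor. Define $\cH$ by replacing one factor $Gy$ in $\cT$ with $y$, and view $\cH$ as a linear map acting on that slot. On tame states, $\|\cT\|_F+\|\cH\|_F\lesssim1$. For $\cT_4$ this follows from
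\[
\sum_{a,b}\|\cK(D_1e_a,D_2e_b)\|_F^2\lesssim\|D_1\|_F^2\|D_2\|_F^2 ,
\]
and for $\cT_6$ from \eqref{eq:bessel} and Lemma~\ref{l:light}(ii). For light $x$,
\[
G'y-Gy=\psi\sum_{s'=(\ell,0)}\beta_{s'}(x^\top G_{s'}y)\,G_{s'}x .
\]
Here $x^\top G_{s'}y$ has $L^4(y)$ norm $\lesssim1$ and is $\lesssim Y(y)^{1/3}/\psi$. So the same arguments give $\|\cT'-\cT\|_F+\|\cH'-\cH\|_F\lesssim\psi$.

Let $\chi_1$ be a smooth cutoff of $\fN$. For $\cT_4$ it equals $1$ on $[0,5]$ and $0$ beyond $6$, and for $\cT_6$ it equals $1$ on $[0,3]$ and $0$ beyond $4$. Define $\Xi$ by $v^\top\Xi v'=\chi_1\langle\cT,v\otimes\cH v'\rangle$. Then $\|\Xi\|_*\lesssim1$ and $\chi_1\|\cT\|_F^2=\tr G\Xi$. We apply Lemma~\ref{l:dec} to each channel $s=(\ell,0)$. On $\mathcal L$,
\[
|(\Xi'-\Xi)M_sx|\lesssim\|\chi_1'\cT'-\chi_1\cT\|_F\,|\cH'M_sx|+\chi_1|(\cH'-\cH)M_sx| .
\]
By (T1), (T2), \eqref{eq:path} and Cauchy--Schwarz, the first term has mean $\lesssim\psi$. So does $\|\Xi'-\Xi\|_F$.

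Expand the second term in powers of $G'-G$. Since $|M_sx|\le C\sqrt n$, the terms of degree at least two are $\lesssim\psi^2\sqrt n=n^{-1/6}$. For $\cT_4$, the linear terms are $\lesssim\psi\|G\cK(M_sx,G_{s'}x)\|_F$. Their mean is $\lesssim\psi$ by Lemma~\ref{l:key} with $O=I$. This proves the bound for $\cT_4$.

For $\cT_6$, the linear terms are $\lesssim\psi$ times the norm of
\[
(x^\top M_s\Sigma_iG_{s'}x)\int(Gy)^{\otimes4}d\cD+\int x^\top M_s(yy^\top-\Sigma_i)G_{s'}x\;(Gy)^{\otimes4}d\cD .
\]
The second summand has $L^2(x)$ norm $\lesssim1$, by \eqref{eq:bessel} in $y$ and \eqref{eq:qf} in $x$. The first has mean norm $\lesssim\psi^{-1}\|\cT_4\|_F$, by \eqref{eq:tame}. The bound for $\cT_4$ now gives the bound for $\cT_6$.

Finally, $\|Q(I-\Pi_\theta)\|\le\theta^{1/8}$, and $Q\Pi_\theta$ is $G$ times a matrix of norm at most $1/\theta$. Hence $\Theta(Q)\lesssim\theta^{1/8}+\theta^{-3}\|\cT_4\|_F$. Take $\theta=n^{-1/48}$.
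\end{proof}

\subsection{Replacing one row}

\begin{lemma}[Replacement]\label{l:swap}
There is $c_2=c_2(q)>0$ such that, for a random state $\cX$ that omits only row $i$,
\[
\Big|\E\int F(\cX+x)\,d\cD(x)\Big|\lesssim n^{-1-c_2}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: expansion.} By Lemma~\ref{l:light}, states with $\fN>3$ and rows that are not light contribute $\lesssim\psi^r$. Otherwise we expand $F(e+h)$ to third order. By (T1) and (T2), the remainder has mean $\lesssim\psi^r$.

Next insert \eqref{eq:incr}, and expand the logarithms and $\beta_s=b_{is}\sum_{d\ge0}(b_{is}\psi Z_s)^d$. The coefficient of $\psi^d$ is a combination of products of $d$ factors. Each factor is some $Z_s$ or a quadratic form from \eqref{eq:incr}, and at least one is leading. The factor $(x^\top A_s\hat y)^2$ always comes with $x^\top A_s^2x$. So for a fixed tuple of probes, each such product is $\lesssim\mathcal U^d$, where
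\[
\mathcal U=1+\max_s|Z_s|+Y(x)+\psi^{-1}Y(x)^{1/2}\sum_y\rho(x,y)
\]
and $y$ runs over the vectors in the tuple. Lemma~\ref{l:light} and H\"older's inequality give $\|\mathcal U\|_{L^r}\lesssim1$.

If $x$ is light and the tuple has no jump, then $\psi\,\mathcal U\lesssim1$. Stopping at order three then leaves an error $\lesssim(\psi\,\mathcal U)^r$. The complementary event has probability $\lesssim\psi^r$. On it, the terms of order $d\le3$ have mean $\lesssim\psi^d\psi^{r-d}$. Integrating over the probes,
\[
\int F(\cX+x)\,d\cD(x)=\sum_{d\le3}\psi^d\int\mathcal P_d\,d\cD+O_\lesssim(\psi^r),
\]
where $\mathcal P_d$ is the integrated polynomial of order $d$. The terms $d=0$ and $d=1$ vanish.

\emph{Step 2: third order.} Consider one product of three factors. In each factor replace $x^\top Bx$ by $x^\top\Pi B\Pi x$, where $\Pi=\Pi_\theta$. For a factor $Z_s$, also change the constant so as to keep the mean. By (T4) and \eqref{eq:qf}, the factors have $L^2$ norm $\lesssim1$ and change by $\lesssim\theta^{1/8}$ in $L^2$. So the product changes by $\lesssim\theta^{1/8}$ in $L^{2/3}$.

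Both products have $L^{r/3}$ norm $\lesssim1$, by the bound through $\mathcal U$, Lemma~\ref{l:light}(ii) and $Y(\Pi x)\le Y(x)$. Since $r/3>1$, interpolation shows that the change is $\lesssim\theta^c$ in $L^1$ for some $c=c(q)>0$.

The new product is an even polynomial of degree at most six in $Gx$. Its coefficient tensors have Frobenius norm $\lesssim\theta^{-6}$. Hence
\[
\Big|\int\mathcal P_3\,d\cD\Big|\lesssim\mathbf 1_{\fN\le3}\big[\theta^c+\theta^{-6}(\|\cT_4\|_F+\|\cT_6\|_F)\big].
\]
Taking $\theta=n^{-1/288}$ and using Lemma~\ref{l:small}, the mean of the right side is bounded by a negative power of $n$.

\emph{Step 3: second order.} The quantity $\int\mathcal P_2\,d\cD$ is a combination, with deterministic coefficients of total size $\lesssim1$, of terms
\[
\tr A_s\Xi,\qquad \Xi=\int P\,\cK(B)\,dW_d,\qquad d\in\{1,2\}.
\]
Here $A_sP$ and $B$ are as in (T4), and the integral is over the probes of the relevant types. By (T4), $\|\Xi\|_*\lesssim1$ and $\|\Xi\|_F\lesssim\mathbf 1_{\fN\le2}\Theta(Q)$.

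We apply Lemma~\ref{l:dec} and adopt its notation, so that $x$ now denotes a row of the random state. On $\mathcal L$, both $\Xi$ and $\Xi'$ vanish unless $\fN,\fN'\le3$. By (T2), dropping jumps and the new probe changes $\Xi'-\Xi$ by $\lesssim\psi^r$ in norm, and $\psi^r\sqrt n\le\psi^{3/2}$. What remains is
\begin{equation}\label{eq:three}
\int P'\cK(B')\,d(W_d'-W_d)+\int(P'-P)\cK(B')\,dW_d+\int P\,\cK(B'-B)\,dW_d .
\end{equation}

Since $G\preceq G'$, operator monotonicity gives $Q^2\preceq Q'^2$. Apply the first two terms of \eqref{eq:three} to $M_sx$. By (T1) and (T3)--(T5), the result has norm
\[
\lesssim\psi\int f_4\,|Q'\cK(B')M_sx|\,d\fm .
\]
Here $\fm$ is $\fm_d$ or $\fm_{d+1}$, restricted to tuples without jumps, and $f_4$ has $L^4(x)$ norm $\lesssim1$. We use Cauchy--Schwarz. For the factor $f_4$, we note that $\fm_d$ and $\fm_{d+1}$ do not depend on $x$. For the other factor, we bound $\fm$ by a multiple of the corresponding measure for $\cX'$ and apply \eqref{eq:path}. This gives the bound $\psi(\E\mathbf 1_{\fN'\le3}\Theta(Q')^2)^{1/2}$.

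For the third term we use (T5). A summand $\psi f_2B$ contributes $\psi|f_2|\,|P\cK(B)M_sx|$. By the symmetry of $\cK$, a summand $\psi(QDx)(Qf_3)^\top$ contributes at most
\[
\psi|f_3|\,\|(PQ^{-1})\,Q\,\cK(M_sx,QDx)\,Q\|_F .
\]
Both have conditional mean $\lesssim\psi\Theta(Q)$, the second by Lemma~\ref{l:key}.

The Frobenius norm of \eqref{eq:three} has mean $\lesssim\psi\,\E_\star\mathbf 1_{\fN,\fN'\le3}(\Theta(Q)^2+\Theta(Q')^2)^{1/2}$ or at most the bound just found for the first two terms, directly from (T3)--(T5) and the definition of $\Theta$. As $\Theta(Q)\lesssim1$ on tame states, Lemmas~\ref{l:dec} and~\ref{l:small} give $|\E\tr A_s\Xi|\lesssim\psi^{3/2}+\psi n^{-c_1/2}$. Since $\psi^3=1/n$ and $r>3$, the three steps prove the lemma.
\end{proof}

\subsection{Conclusion}

Sum Lemma~\ref{l:swap} over $i$, and choose $\ep$ so small that the powers of $\Lambda$ are at most $n^{c_2/2}$. We obtain
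\begin{equation}\label{eq:cmp}
|\E_\mu F-\E_{\tilde\mu}F|\le Cn^{-c_2/2}.
\end{equation}
With $f=1$, this and \eqref{eq:gauss} give $\E_\mu\chi(\fN)\ge1-Cn^{-c_2/2}$.

It remains to relate $\xi_a$ to the eigenvalues. Put $g_a=\operatorname{Re}z_a$, $l_0=\Lambda^{-4}$, and $\phi(\lambda)=\pi^{-1}\operatorname{Im}[\log(1-\lambda/z_a)+\lambda/z_a]$ for $\lambda\ge0$. Then $\phi(0)=0$ and $\pi\phi'(\lambda)=\eta|z_a-\lambda|^{-2}-\eta|z_a|^{-2}$. Up to an error $O(\eta\lambda^2/l_0^3)$, the value $\phi(\lambda)$ therefore equals $0$ for $\lambda\le g_a-l_0$, equals $1$ for $\lambda\ge g_a+l_0$, and lies in $[0,1]$ in between.

Let $\mathsf N_a(\lambda)$ count the eigenvalues of $G_{(\ell_a,0)}$ above $\lambda$. On $\{\fN\le2\}$, $\|G\|_F$ is at most an absolute power of $\Lambda$. So for $C_0$ large,
\[
\mathsf N_a(g_a+l_0)-\tfrac14\le\xi_a\le\mathsf N_a(g_a-l_0)+\tfrac14 .
\]
The $k_a$-th eigenvalue of $G_{(\ell_a,0)}$ is $1/(\Lambda-V_a)$, so moving $g_a$ by $l_0$ moves $t_a$ by $O(\Lambda^{-2})$. Take $f=\prod_af_0(\xi_a-k_a+1)$, where $f_0=1$ on $(-\infty,1/4]$ and $f_0=0$ on $[3/4,\infty)$. On $\{\fN\le2\}$, $f$ then lies between the indicators of the events $\{V_a\le t_a\mp C\Lambda^{-2}\ \forall a\}$. Now \eqref{eq:cmp}, together with the coupling used for the truncation, proves the theorem.\qed

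\section{Proof of Theorem~\ref{t:tw}}\label{a:tw}

By Theorem~\ref{t:main} with one block, we may assume the rows are Gaussian. Put $t=1/(2K)$ and $\Sigma_j^0=\Sigma_j-tI$. Write $N/\sqrt n=N_0+W$, where $N_0$ has independent rows $\mathcal N(0,\Sigma_j^0/n)$, and $W$ is independent of $N_0$ with i.i.d.\ $\mathcal N(0,t/n)$ entries. For $w>\|N_0\|^2$ define
\[
A=1+\frac tn\tr(wI-N_0^\top N_0)^{-1},\qquad \underline A=1+\frac tn\tr(wI-N_0N_0^\top)^{-1},\qquad \varphi(w)=wA\underline A .
\]
We use the following result of Zhang and Pan \cite[Theorem 2.1]{ZP}, rewritten in a form that is invariant under scaling and transposition. \emph{Let $N_0$ be deterministic with bounded norm, and let $p/n$ be bounded away from $0$ and $\infty$. Suppose the largest critical point $\omega$ of $\varphi$ satisfies $\omega\ge\|N_0\|^2+c$. Then}
\begin{equation}\label{eq:zp}
\frac{\|N_0+W\|^2-\varphi(\omega)}{\varsigma}\Rightarrow\mathrm{TW}_1,\qquad \varsigma^3=\frac{t^2\omega^2(A+\underline A)^2\varphi''(\omega)}{2n^2}.
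\end{equation}
Their theorem takes $N_0$ diagonal and $p/n$ convergent. Orthogonal invariance of $W$ and passing to subsequences remove these restrictions. We verify the hypothesis conditionally on $N_0$.

\emph{Step 1: matching the Dyson equations.} Let $(b^0,M^0)$ solve \eqref{eq:dyson} with equality for $(\Sigma_j^0)$ at the point $w$. Put $A^0=1+t\tr M^0/n$. Substitution shows that $b=A^0b^0$ and $M=M^0/A^0$ solve the equations for $(\Sigma_j)$ at
\[
A^0\Big(w+\frac tn\sum_jb_j^0\Big)=A^0\big(wA^0+t(1-p/n)\big).
\]
The equality uses $\sum_jb_j^0=n-p+w\tr M^0$. Let $\varphi^0(w)$ be this value for the least solution. It is feasible, so $\varphi^0(w)\ge E_+$.

Conversely, take the least solution $(b,M)$ at $E_+$. By monotonicity it is the limit of the least solutions as $E\downarrow E_+$, so its matrix $L$ has spectral radius at most one. Since $\Sigma_j\succeq2tI$, we have $t\tr M/n\le1/2$. So the substitution can be inverted with $A^0\in[1,2]$. This gives a bounded solution for $(\Sigma_j^0)$ at some point $\omega_+$. The least solution at $\omega_+$ is no larger, so $\varphi^0(\omega_+)=E_+$.

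Because $\Sigma_j^0\preceq(1-t/K)\Sigma_j$, the matrix $L^0$ of this solution satisfies $L^0\le(1-t/K)^2L$ entrywise. As in Lemma~\ref{l:stab}, the vector $v=(I-L^0)^{-1}\mathbf 1$ has entries in $[1,C]$. Replace $a^0$ by $a^0+\epsilon v$ and $\omega_+$ by $\omega_+-c\epsilon$. The left side of the inequality in \eqref{eq:dyson} grows by at most $\epsilon(v-\mathbf 1)+Cc\epsilon+C\epsilon^2$, which is at most $\epsilon v$ for small constants $c$ and $\epsilon$. Hence $\omega_+-3c'$ is $K'$-feasible for $(\Sigma_j^0)$, for some constants $c'>0$ and $K'$.

\emph{Step 2: the critical point.} Apply Lemma~\ref{l:avg} to $N_0$ with $\upsilon=n^{-9/20}$. Use a fine grid and the identity $w\underline A=wA+t(1-p/n)$. With high probability $\|N_0\|^2\le\omega_+-2c'$, and uniformly on $\mathcal I=[\omega_+-c',\omega_++c']$,
\begin{equation}\label{eq:unif}
|A-A^0|+|\varphi-\varphi^0|\le n^{-27/40+1/200}=o(n^{-2/3}).
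\end{equation}

Both $A$ and $\underline A$ are power series in $1/w$ with nonnegative coefficients. So $\log\varphi$ is convex in $\log w$. The second derivative of $\log A$ in $\log w$ is the variance of the exponent under the weights given by the terms of the series. On $\mathcal I$, both the constant term and the rest of the series carry weight bounded below. Hence $\log\varphi$ is strongly convex in $\log w$ there.

By \eqref{eq:unif} and Step 1, $\varphi$ has a unique critical point $\omega$, with $\omega=\omega_++o(1)$ and $\varphi(\omega)=E_++o(n^{-2/3})$. Also $\varphi''(\omega)$ is bounded above and below.

The derivatives of $A$ are bounded on $\mathcal I$. So \eqref{eq:unif} implies that any two realizations in this event have first and second derivatives that differ by $o(1)$. Thus $n^{2/3}\varsigma=1/\gamma_n+o(1)$ for a deterministic $\gamma_n$ bounded away from $0$ and $\infty$. The theorem now follows from \eqref{eq:zp}.\qed

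\section{Proof of Theorem~\ref{t:flip}}\label{a:flip}

\emph{Step 1: stacking the copies.} Condition on $S$. We may assume $\max|S_{ij}|=o(n^{-1/3})$. Let $s_j$ be the $j$-th row of $S$, let $y_j=s_j+x_j$, and let $r_{jt}$ be the sign vector for row $j$ in trial $t$. Consider the independent vectors
\[
(x_j,\ r_{j1}\circ y_j,\ \dots,\ r_{jT}\circ y_j)\in\R^{(T+1)p}.
\]
Their second moment matrices are $\operatorname{diag}(\Sigma_j,\Sigma_j',\dots,\Sigma_j')$. Here $\Sigma_j'-\Sigma_j$ is the part of $s_js_j^\top$ within groups. So $\Sigma_j\preceq\Sigma_j'\preceq(1+\delta_n)\Sigma_j$ with $\delta_n=o(n^{-2/3})$.

These vectors satisfy Condition~\ref{c:mom}. Given $x_j$, a quadratic form with matrix $A$ is a multilinear polynomial of degree two in the signs. Its constant term is a quadratic form in $x_j$, plus a linear form with coefficient norm at most $C\|A\|_F$, plus a constant. So it obeys \eqref{eq:qf}.

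Every other coefficient is a sum of boundedly many products of two linear forms in $x_j$ or $y_j$. Its $L^q$ norm is at most $n^{o(1)}$ times the Frobenius norm of the corresponding entries of $A$, and different coefficients use different entries. Khintchine's inequality for polynomials of degree two, followed by Minkowski's inequality in $L^{q/2}$, gives \eqref{eq:qf}.

The witness $(a_j)$ for $E_+$ also shows that $(1+\delta_n)E_+$ is $2K$-feasible for $(\Sigma_j')$. So Theorem~\ref{t:main} applies to the $T+1$ blocks. In the Gaussian model the blocks are independent. By Anderson's inequality \cite{And}, the top eigenvalue of each lies stochastically between that of the Gaussian model for $(\Sigma_j)$ and $1+\delta_n$ times it.

By Theorem~\ref{t:tw}, the squared norms of $N$ and of the $T$ signflips of $X$, under a common centering and scaling, converge jointly to independent $\mathrm{TW}_1$ variables. Let $\hat\sigma$ be the cut-off of FlipPA. It follows that
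\begin{equation}\label{eq:rank}
\Pr[\|N\|>\hat\sigma]\to\alpha,\qquad n^{1/6}(\|N\|-\hat\sigma)\text{ converges to a continuous law along subsequences.}
\end{equation}

\emph{Step 2: parts (a) and (b).} Weyl's inequality gives $\sigma_{k+1}(X)\le\|N\|$, with equality when $k=0$. With \eqref{eq:rank}, this proves (a). Part (b) holds because $\hat\sigma=\|N\|+o_P(\sqrt n)$.

\emph{Step 3: part (c).} Let $\mathsf H$ and $\mathsf V$ be the symmetric dilations of $N/\sqrt n$ and $S/\sqrt n$. Let $(\lambda,v)$ be the top eigenpair of $\mathsf H$, and let $(\lambda_a,v_a)$ be the ordered eigenpairs of $\mathsf H+\mathsf V$. Since $v$ is independent of $S$, both $|\mathsf Vv|^2$ and $v^\top\mathsf Vv$ are $O_P(1/n)$.

With probability tending to one, $\lambda_a-\lambda\ge1/K$ for $a\le k$. From $(\lambda_a-\lambda)v_a^\top v=v_a^\top\mathsf Vv$, we get $\sum_{a\le k}(v_a^\top v)^2=O_P(1/n)$ and
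\[
v^\top\mathsf Vv=\sum_a(\lambda_a-\lambda)(v_a^\top v)^2\le K|\mathsf Vv|^2-(\lambda-\lambda_{k+1})\big(1-O_P(1/n)\big).
\]
Hence $0\le\|N\|-\sigma_{k+1}(X)=O_P(n^{-1/2})$. By \eqref{eq:rank}, $\Pr[\hat k>k]\to\alpha$. Combining this with (b) completes the proof.\qed

\end{document}
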